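\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{defn}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\Zpbar}{\overline{\Z}_p}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\Ut}{\widetilde{\U}}
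\newcommand{\KK}{\mathcal K}
\newcommand{\M}{\mathfrak M}
\newcommand{\m}{\mathbf m}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\unr}{{\rm unr}}
\newcommand{\cris}{{\rm cr}}
\newcommand{\st}{{\rm ss}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}
\title{Serre Weights for $\GL_n$ over Highly Ramified Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Notation, terminology, and results}

\noindent Let $p$ be an odd prime and let $n\ge 2$. The letters $K$ and $L$ denote finite extensions of $\Q_p$. The field $K$ has ramification index $e$, uniformizer $\pi$, and residue field $k$ of order $q=p^f$. We fix a geometric Frobenius element $\Phi\in W_K$ lifting ${\rm Art}_K(\pi)$, and write $\unr(a)$ for the unramified character sending $\Phi$ to $a$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$ and reduction $\omega$. A tilde denotes a Teichm\"uller lift. Coefficients lie in a sufficiently large finite extension of $\Q_p$, with integers $\OO$, uniformizer $\varpi$ and residue field $\F$.

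A \emph{Serre weight} is an irreducible $\Fpbar$-representation of $\GL_n(k)$. We say that it \emph{matches} $\rhobar:G_K\to\GL_n(\Fpbar)$ if its central character is the restriction to $\OO_K^\times$ of $(\omega^{n(n-1)/2}\det\rhobar)\circ{\rm Art}_K$.

Let $F$ be an imaginary CM field. Suppose that $F/F^+$ is unramified at all finite places and split at all places above $p$. Let $G/F^+$ be a unitary group in $n$ variables, split by $F$, compact at infinity and quasi-split at all finite places. For each place $v\mid p$ of $F^+$ choose a place of $F$ above it, again written $v$, and put
$$G_p=\prod_{v\mid p}\GL_n(F_v),\qquad K_p=\prod_{v\mid p}\GL_n(\OO_{F_v}).$$
Given $\rbar:G_F\to\GL_n(\Fpbar)$, write $\rhobar_v=\rbar|_{G_{F_v}}$. Let $W(\rbar)$ be the set of weights $\sigma=\otimes_{v\mid p}\sigma_v$ which embed $K_p$-equivariantly in the space of mod $p$ automorphic forms on $G$ of some tame level, localized at $\rbar$. We use the normalizations of \cite{CHT,CEGGPS}, so that trivial coefficients correspond to Hodge--Tate weights $0,\dots,n-1$. We make the usual assumptions:
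\begin{enumerate}
\item[(H1)] $\rbar$ is ramified only at places which are split over $F^+$;
\item[(H2)] $\rbar(G_{F(\zeta_p)})$ is adequate in the sense of \cite{BLGGT}, and $\zeta_p\notin\overline F^{\ker{\rm ad}\,\rbar}$;
\item[(H3)] $\rbar$ has a lift which is potentially diagonalizable at $p$ and comes from a regular algebraic conjugate self-dual cuspidal (RACSDC) representation.
\end{enumerate}

The question of which $\rhobar$ have lifts of a given type goes back, for two-dimensional potentially Barsotti--Tate lifts, to \cite{CDT} and \cite{Savitt}. Its general form is the weight part of Serre's conjecture, which asks for $W(\rbar)$. We will determine this set in every dimension when the $F_v$ are sufficiently ramified and the $\rhobar_v$ are semisimple. No genericity is assumed.

\begin{thm}\label{main}
Suppose that $\rbar$ satisfies {\rm (H1)--(H3)}. Suppose also that for every $v\mid p$ the representation $\rhobar_v$ is semisimple and $e(F_v/\Q_p)\ge p$. Then $\otimes_v\sigma_v\in W(\rbar)$ if and only if $\sigma_v$ matches $\rhobar_v$ for every $v$.
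\end{thm}

There is a purely local counterpart. Let $\X_n$ be the Emerton--Gee stack of $K$.

\begin{thm}\label{local}
Suppose that $e\ge p$ and that $\rhobar:G_K\to\GL_n(\Fpbar)$ is semisimple. Let $\psi_1,\dots,\psi_n$ be any characters of $G_K$ whose product agrees with $\det\rhobar$ on inertia. Consider the successive extensions whose $j$th graded piece is an unramified twist of $\psi_j$, no ratio of two different graded pieces being $\omega$. Then $\rhobar$ lies in the closure of this locus in $\X_n$.
\end{thm}

These closures are the irreducible components of $\X_{n,\rm red}$, apart from those whose general member involves a tr\`es ramifi\'ee extension \cite{EG}.

For semisimple $\rhobar$, Gee, Herzig and Savitt \cite{GHS} define $W^\exists_{\rm cris}(\rhobar)$, respectively $W^\forall_{\rm cris}(\rhobar)$, to be the set of weights $\sigma$ such that $\rhobar$ has a crystalline lift of some, respectively every, Hodge type lifting $\sigma$. They conjecture that these two sets coincide and describe $W(\rbar)$.

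\begin{cor}
Under the hypotheses of Theorem \ref{main},
$$W(\rbar)=\bigotimes_{v\mid p}W^\forall_{\rm cris}(\rhobar_v)=\bigotimes_{v\mid p}W^\exists_{\rm cris}(\rhobar_v).$$
\end{cor}

\begin{proof}
At sufficiently small level, automorphic forms on $G$ lift to characteristic zero. So local-global compatibility puts the first set inside the second, which lies inside the third. Taking determinants shows that every member of $W^\exists_{\rm cris}(\rhobar_v)$ matches $\rhobar_v$. This proves the ``only if'' part of Theorem \ref{main}, and the ``if'' part makes all the inclusions equalities.
\end{proof}

\begin{remark}
For $n=2$ the conjecture is known over every $K$; see \cite{GS,GLS}. For $n=3$ see \cite{BLL}. For general $n$ it is known when $K$ is unramified and $\rhobar$ is sufficiently generic \cite{LLHLM}, and \cite{BGK} proves weight elimination over unramified fields without genericity. Over ramified fields, \cite{extremal} proves elimination and the modularity of extremal weights, under a genericity hypothesis which cannot hold when $e\ge p$. Automorphy lifting theorems, as applied in \cite{BLGGn}, show that \emph{some} constituent of a suitable Weyl module is modular. The difficulty is to single out a given constituent. We do this without any knowledge of decomposition numbers, and without local models in regular weight.
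\end{remark}

\begin{remark}
The bound $e\ge p$ is sharp. Take $n=2$, $f=2$, $e=p-1$ and the weight ${\rm Sym}^0\otimes{\rm Sym}^{p-1}$. By \cite{GLS}, and in the normalization used there, the inertial characters of a split representation with this weight are of the form $\omega_2^{d_0+pd_1}$ with $d_0\in[0,p-1]$ and $d_1\in[0,p-2]\cup[p,2p-2]$. The character $\omega_2^{-1}$ is not of this form. We do not determine $W(\rbar)$ when $e<p$, or when $\rhobar_v$ is not semisimple.
\end{remark}

\begin{example}
Suppose that each $F_v$ is $\Q_p(\zeta_{p^2})$ and each $\rhobar_v$ is trivial. Ordinary lifts, as in \cite{GG}, account only for the highest weights all of whose entries are divisible by $p-1$. Theorem \ref{main} says that every irreducible representation of $\prod_v{\rm PGL}_n(\F_p)$ is a weight of $\rbar$.
\end{example}

The rest of the paper proves Theorems \ref{main} and \ref{local}.

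\section{Deformation theory}

Geometric points take values in algebraically closed fields $\kappa\supset\Fpbar$, which we enlarge freely. We also enlarge $\OO$ freely, so that all the components we mention are geometric. The letter $\Lambda$ denotes a complete discrete valuation ring, flat over $\OO$, with residue field $\kappa$.

\subsection{Stacks of $(\varphi,\Gamma)$-modules}

We recall what we need from \cite{EG}. The stack $\X_n$ classifies \'etale $(\varphi,\Gamma)$-modules of rank $n$. It is limit preserving, has affine diagonal, and is the union of closed algebraic substacks of finite type, one of which is $\X_{n,\rm red}$. Its points over finite $\OO$-algebras are Galois representations, and we use the language of representations over any ring. A character over a local domain of characteristic $p$ has the form $\chi\cdot\unr(a)$, where $a$ is a unit, $\chi:G_K\to\F^\times$ and $\chi(\Phi)=1$. Restriction from $K$ to $L$ is an affine morphism of finite type. Cohomology is computed by a perfect complex in degrees $[0,2]$, compatibly with base change, and $H^1$ classifies extensions.

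For a tame inertial type $\tau$, let $\X_n^{\cris,\tau}\subset\X_n^{\st,\tau}$ be the potentially crystalline and potentially semistable substacks of type $\tau$, with Hodge--Tate weights $0,\dots,n-1$ at every embedding. They are $\OO$-flat $p$-adic formal stacks, topologically of finite type. Their versal rings at $\rhobar$ are Kisin's quotients $R^{\cris,\tau}$ and $R^{\st,\tau}$ of the framed deformation ring $R$ of $\rhobar$. These rings are reduced, and $R^{\cris,\tau}[1/p]$ is regular \cite{KisinPST}.

The traces of elements of $W_K$ on the Weil--Deligne representation $WD$ are global functions on $\X_n^{\st,\tau}$, once $p$ is inverted. Indeed, they are functions on the proper cover by Breuil--Kisin modules of \cite[\S\S4.5--4.8]{EG}. This cover becomes an isomorphism over each versal ring after inverting $p$, so they descend by the theorem on formal functions. (See also \cite{Lee,Wang}.) We may therefore define $P_j$ to be the characteristic polynomial of $q^{-j(j-1)/2}\Phi$ on $\wedge^jWD$. By weak admissibility its roots are integral at every point.

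\subsection{Points near $\rhobar$}

Fix $\rhobar:G_K\to\GL_n(\F)$. A closed algebraic substack $\Y\subset\X_n$ cuts out a quotient $R_\Y$ of $R$. The versal morphism $\Spf R_\Y\to\Y$ extends uniquely to $\Spec R_\Y\to\Y$, and this morphism is regular, that is, flat with geometrically regular fibres.

Let $\T$ be an algebraic stack of finite type over some $\OO/\varpi^m$, with a morphism to $\X_n$. The morphism factors through some $\Y$, and we put
$$\T_{\rhobar}=\T\times_\Y\Spec R_\Y .$$
This does not depend on $\Y$, and it is regular over $\T$. If $\T$ is a $p$-adic formal stack we make the same definition modulo each $\varpi^m$. By uniqueness, the construction is compatible with restriction from $K$ to $L$. We call the points of $\T_{\rhobar}$ points \emph{near $\rhobar$}.

An $A$-valued point near $\rhobar$ has an underlying homomorphism $R\to A$, which need not be local. Its $(\varphi,\Gamma)$-module can be reducible even when $\rhobar$ is irreducible. Our argument depends on this.

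\subsection{Flags}

The following construction is that of \cite[Chapter 5]{EG}. Our filtrations are increasing.

\begin{lemma}\label{smooth}
Let $D_1,\dots,D_r$ be $(\varphi,\Gamma)$-modules over a stack $\T$ of finite type. Over the open locus in $\T$ where $H^2(D_b^\vee\otimes D_a)=0$ for all $a<b$, the stack of filtered modules with graded pieces $D_1,\dots,D_r$ is smooth over $\T$.
\end{lemma}

\begin{proof}
Let $D'$ be a successive extension of $D_1,\dots,D_{r-1}$. Then $H^2(D_r^\vee\otimes D')=0$, so locally the cohomology of $D_r^\vee\otimes D'$ is computed by a complex $C^0\to C^1$ of vector bundles. The extensions of $D_r$ by $D'$ form the smooth stack $[C^1/C^0]$. Now use induction on $r$.
\end{proof}

Stacks of successive extensions will always be restricted to this open locus. We need two of them.
\begin{itemize}
\item For characters $\chi_j:G_K\to\F^\times$ with $\chi_j(\Phi)=1$, the formal stack $\B^\chi$ has graded pieces $\epsilon^{1-j}\tilde\chi_j\unr(a_j)$, $1\le j\le n$, where $(a_j)$ varies in $\Gm^n$.
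\item For $1\le i<n$ and a two-dimensional tame type $\tau_2$, the formal stack $\PP_i^{\tau_2}$ is defined in the same way with all $\chi_j$ trivial, except that the $i$th and $(i+1)$st pieces are replaced by a single piece $\epsilon^{1-i}\otimes D$, where $D$ varies in $\X_2^{\cris,\tau_2}$.
\end{itemize}
Both stacks are reduced and $\OO$-flat. At a $\Zpbar$-point, $D_b^\vee\otimes D_a$ has negative Hodge--Tate weights and vanishing $H^2$, so that $H^1_f=H^1$. Both stacks therefore map to a potentially crystalline stack $\X_n^{\cris,\tau}$. Let $\widetilde\PP_i$ be the pullback of $\PP_i^{1}$ to the normalization of $\X_2^{\cris,1}$, where $1$ is the trivial type.

\begin{lemma}\label{comp}
Let $\mathcal C$ be a connected component of $\B^\chi_{\rhobar}$ or of $\widetilde\PP_{i,\rhobar}$. There is a unique irreducible component of $\Spec R^{\cris,\tau}$ which contains the images of all the $\Lambda$-points of $\mathcal C$.
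\end{lemma}

\begin{proof}
The stacks $\B^\chi$ and $\widetilde\PP_i$ have normal, $\OO$-flat, excellent charts, and $\mathcal C$ is regular over one of them modulo each $\varpi^m$. By Andr\'e's theorem on the localization of formal smoothness, $\mathcal C$ has charts $\Spf A$ with $A$ an $\OO$-flat normal domain. The connected scheme $\Spec A[1/p]$ maps to a single component of the regular scheme $\Spec R^{\cris,\tau}[1/p]$. Overlapping charts give the same component.
\end{proof}

\begin{defn}
A \emph{generic flag} $z$ is a $\kappa$-point of $\X_{n,\rm red}$ near $\rhobar$, together with a full filtration with graded pieces $\omega^{1-j}\chi_j\unr(a_j)$, such that $a_1,\dots,a_n\in\kappa^\times$ are multiplicatively independent. We call the $\chi_j$ its \emph{characters} and the $a_j$ its \emph{parameters}.
\end{defn}

Spread out the filtered module over an $\F$-domain of finite type. At a general closed point, Tate duality shows that the groups $H^2$ of Lemma \ref{smooth} vanish. Hence $z$ is a point of $\B^\chi_{\rhobar}$, and Lemma \ref{comp} attaches to it a component $C(z)$ of a potentially crystalline deformation ring of $\rhobar$. The restriction $z_L$ is again a generic flag. Lifting $z$ to a $\Lambda$-point, we see that $C(z)$ restricts into $C(z_L)$.

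If $\rhobar=\oplus_j\psi_j$ is a sum of characters, then the deformation $\oplus_j\psi_j\unr(1+t_j)$ over $\F[[t_1,\dots,t_n]]$ defines a generic flag. We call such a flag \emph{basic}. Its component contains a direct sum of characters.

\begin{defn}\label{steps}
We say that a generic flag $z'$ is obtained from a generic flag $z$ by a \emph{step} if one of the following holds.
\begin{enumerate}
\item[(a)] They lie on the same connected component of some $\B^\chi_{\rhobar}$.
\item[(b)] There are a local domain $A$, an $A$-point of $\X_{n,\rm red}$ near $\rhobar$, and a filtration of its $(\varphi,\Gamma)$-module with terms of every rank except $i$, such that $z$ refines the closed fibre, $z'$ refines the generic fibre, and the $i$th parameter of $z'$ lies in the maximal ideal of $A$.
\end{enumerate}
A generic flag $z$ is \emph{accessible} if, for some finite $L/K$, the flag $z_L$ is obtained from a basic flag by finitely many steps.
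\end{defn}

Restriction preserves basic flags and steps. Hence steps preserve accessibility, and $z$ is accessible if and only if $z_L$ is.

\subsection{Strategy of the proof}

We will prove the following two theorems. The first requires no hypothesis on the $F_v$ or the $\rhobar_v$.

\begin{thm}\label{accmod}
Suppose that $\rbar$ satisfies {\rm (H1)--(H3)}. For each $v\mid p$ let $z_v$ be an accessible generic flag near $\rhobar_v$, with characters $\chi_{v,j}$. Let $\sigma_v$ be a Serre weight such that the diagonal torus acts through $\otimes_j\chi_{v,j}\circ{\rm Art}_{F_v}$ on the coinvariants of $\sigma_v$ under the lower unipotent subgroup. Then $\otimes_v\sigma_v\in W(\rbar)$.
\end{thm}

\begin{thm}\label{exist}
Suppose that $e\ge p$, that $\rhobar$ is semisimple, and that $\prod_j\omega^{1-j}\chi_j$ agrees with $\det\rhobar$ on inertia. Then there is an accessible generic flag near $\rhobar$ with characters $\chi_1,\dots,\chi_n$.
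\end{thm}

The coinvariants in Theorem \ref{accmod} are always one-dimensional, so together these imply Theorem \ref{main}. Every point near $\rhobar$ specializes to $\rhobar$, so Theorem \ref{exist} implies Theorem \ref{local}.

To prove Theorem \ref{accmod}, we show that the automorphy of $C(z)$ survives each step. For a step of type (b) we change the type of a rank $2$ subquotient to a cuspidal one. This is the device by which Kisin \cite{Kisin} passes from ordinary to non-ordinary Hilbert modular forms. Here it is applied at a non-closed point of characteristic $p$, where the $(\varphi,\Gamma)$-module has such a subquotient although the Galois representation need not. Points of characteristic $p$ were first used to propagate automorphy by Skinner and Wiles \cite{SW}, and partially ordinary loci also appear in \cite{extremal,Lee}. To prove Theorem \ref{exist}, we split off one character at a time by means of explicit Kisin modules with descent data.

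\section{A lifting lemma}

Let $z$ be a generic flag with characters $\chi_j$ and parameters $a_j$. We consider two situations.
\begin{enumerate}
\item[(I)] $J=\{1,\dots,n\}$, $\tau=\oplus_j\tilde\chi_j$ and $\Y=\B^\chi$.
\item[(II)] All $\chi_j$ are trivial, $J=\{1,\dots,n\}\smallsetminus\{i\}$, $\tau=1^{\oplus(n-2)}\oplus\tau_2$ with $\tau_2$ tame and cuspidal, and $\Y=\PP_i^{\tau_2}$.
\end{enumerate}

\begin{lemma}\label{lift}
Let $y:R^{\st,\tau}\to\Lambda$ lift the homomorphism $R\to\kappa$ underlying $z$. Suppose that for each $j\in J$ the polynomial $y(P_j)$ has a root in $\Lambda$ lifting $a_1\cdots a_j$. Then $y$ underlies a $\Lambda$-point of $\Y_{\rhobar}$ which lifts $z$ (with its $i$th term omitted in situation {\rm (II)}).
\end{lemma}

\begin{proof}
Let $\X^\sharp$ be the reduced $\OO$-flat closed substack of $\X_n^{\st,\tau}\times\mathbb A^J$ defined by the equations $P_j(Y_j)=0$. The hypothesis provides a $\Lambda$-point of $\X^\sharp$. There is a morphism $\Y\to\X^\sharp$, under which $Y_j$ is the value at $\Phi$ of $\epsilon^{j(j-1)/2}$ times the determinant of the term of rank $j$. It suffices to prove that $z$ lies in $\Y$, and that this morphism is smooth at $z$ modulo each $\varpi^m$.

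Spread out the filtered module of $z$ over an $\F$-domain $S\subset\kappa$ of finite type. Taking $Y_j=a_1\cdots a_j$ gives a morphism $\Spec S\to\X^\sharp$, since it does so at the generic point. The $a_j$ are independent, so we may shrink $S$ until the following holds at every closed point $s$: the groups $H^2$ of Lemma \ref{smooth} vanish, and for each $j$ the determinant of the rank $j$ term of $\rho_s$ belongs to a simple eigenvalue of $\Phi$ on $\wedge^j\rho_s$.

Let $(\rho,(Y_j))$ be a $\Zpbar$-point of $\X^\sharp$ lifting $s$. Such points exist by flatness. For $j\in J$ the root $Y_j$ is a unit, so the Newton and Hodge polygons of $\rho$ meet at $j$. If $j<n$, the Hodge polygon has a vertex there, and hence so does the Newton polygon. The part of $D_{\rm pst}(\rho)$ belonging to the $j$ smallest slopes is then weakly admissible. It gives a saturated subrepresentation $\rho_j$ with Hodge--Tate weights $0,\dots,j-1$ and with $(\epsilon^{j(j-1)/2}\det\rho_j)(\Phi)=Y_j$.

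Since the corresponding eigenvalue on $\wedge^j\rho_s$ is simple, $\rho_j$ lifts the rank $j$ term of $\rho_s$. The types of the graded pieces of rank one are tame, so they are determined by their reductions. In situation (II) the remaining piece therefore has type $\tau_2$, and so is potentially crystalline. Thus $\rho$ lies in $\Y$. In particular every $s$ lies in $\Y$, and hence so does $z$.

A simple eigenline deforms uniquely. So $\Y\to\X^\sharp$ induces a closed immersion of deformation spaces at $s$. Its image contains all the $\Zpbar$-points of the target, which is reduced and $\OO$-flat, so it is an isomorphism. The morphism is therefore smooth at $s$, and hence at $z$.
\end{proof}

Note that no two Frobenius eigenvalues of $WD(y)$ have ratio $q$, because the $a_j$ are distinct and the two eigenvalues of a cuspidal piece have half-integral slope. So every component of $\Spec R^{\st,\tau}$ through $y$ is potentially crystalline, and there is only one.

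\section{Rank $2$ subquotients}

We use the following theorem of Kisin, Gee and Imai \cite{Kisin,Gee,Imai}. Given a two-dimensional mod $p$ representation of $G_K$, all its non-ordinary crystalline lifts with Hodge--Tate weights $0,1$ at every embedding lie on one irreducible component of the deformation ring.

\begin{lemma}\label{ranktwo}
Let $z'$ be obtained from $z$ by a step of type {\rm (b)}, and suppose that the characters of both are trivial. Let $\tau_2$ be a tame cuspidal type, and let $y$ be a $\Lambda$-point of $\PP^{\tau_2}_{i,\rhobar}$ lifting $z$. If $\tau_2$ is trivial on $I_L$, then $y_L$ lies on $C(z'_L)$.
\end{lemma}

\begin{proof}
We work over $L$. Let $\mathcal N$ be the normalization of $\X_2^{\cris,1}$, and let $b$ be the trace of Frobenius on $WD$. This function is power-bounded, so it is defined on $\mathcal N$. The $\Fpbar$-points of $\mathcal N$ over a given representation correspond to the components of its deformation ring, and $b$ vanishes exactly at the non-ordinary ones. By the theorem just quoted, the finite morphism $\{b=0\}\to\X_2^{\cris,1}$ has at most one point in each closed geometric fibre. By constructibility, the same holds for every geometric fibre in characteristic $p$. Thus $\widetilde\PP_{i,\rhobar}$ has at most one point over $z_L$ at which $b=0$.

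The point $y_L$ lifts to $\widetilde\PP_{i,\rhobar}$, since $\Lambda$ is normal. Both slopes of a representation of cuspidal type are $1/2$, so $b$ vanishes at the reduction of $y_L$.

Next lift $z'_L$ to a $\Lambda'$-point of $\B^1_{\rhobar}$ and forget the $i$th term of the filtration. This gives a $\Lambda'$-point of $\widetilde\PP_{i,\rhobar}$ lying on $C(z'_L)$. At its reduction $\xi$, the function $b$ equals the $i$th parameter of $z'_L$. Since $\X_2^{\cris,1}$ is closed, the whole family over the ring $A$ of Definition \ref{steps} lies in $\PP^1_{i,\rhobar}$. The normalization is finite, so $\xi$ specializes along this family to a point over $z_L$. At that point $b=0$, because the $i$th parameter lies in the maximal ideal of $A$.

Hence $\xi$ specializes to the reduction of $y_L$, and Lemma \ref{comp} completes the proof.
\end{proof}

\section{Automorphic components}

In this section $\rbar$ satisfies (H1)--(H3).

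\subsection{Base change}

For each $v\mid p$ let $C_v$ be an irreducible component of some $\Spec R^{\cris,\tau_v}_{\rhobar_v}$. We call $(C_v)$ \emph{automorphic} if $\rbar$ has a RACSDC lift which lies on $C_v$ for each $v\mid p$ and is minimally ramified, in the sense of \cite{CHT}, at all other places. By \cite[Theorem A.4.1]{BLGG}, $(C_v)$ is automorphic if every $C_v$ is potentially diagonalizable. This applies to the components of basic flags.

Call $F'/F$ \emph{allowed} if it comes from a solvable totally real Galois extension of $F^+$, is linearly disjoint from $\overline F^{\ker\rbar}(\zeta_p)$, and splits at the places prime to $p$ where $\rbar$ ramifies. Such extensions preserve (H1)--(H3). They exist with any prescribed Galois completions above $p$ \cite[Lemma 4.1.2]{CHT}.

\begin{lemma}\label{descent}
If $F'/F$ is allowed, then $(C_v)$ is automorphic if and only if the tuple of components over $F'$ containing its restriction is automorphic.
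\end{lemma}

\begin{proof}
One direction is solvable base change. For the other, we use \cite{BLGGT}. The global deformation ring over $F'$ with the given local conditions is finite over $\OO$ by Theorem 2.3.2 there. Hence so is the ring over $F$ (Lemma 1.2.3), and it has positive dimension (Proposition 1.5.1). It therefore has a point of characteristic zero. This point is automorphic over $F'$ (Theorem 2.3.1), and so over $F$ by solvable descent.
\end{proof}

\subsection{The patched module}

We apply the patching construction of \cite[\S\S2,4]{CEGGPS} at all places above $p$ together, as in \cite[\S3]{BHS}. At a place prime to $p$ where $\rbar$ ramifies, we take coefficients in the Schneider--Zink type of a minimally ramified lift. Only minimally ramified lifts then contribute (see \cite{Shotton}), and their deformation ring is formally smooth. By (H2) we can make the level small at an auxiliary place where all lifts are unramified.

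The result is a power series ring $R_\infty$ over $\widehat\otimes_{v\mid p}R_{\rhobar_v}$ and a right $R_\infty[G_p]$-module $M_\infty$. For an open subgroup $H\subset K_p$ and a smooth $\OO[H]$-module $W$ of finite type, put $M(W)=M_\infty\otimes_{\OO[[H]]}W$. Let $M_1$ be the coinvariants of $M_\infty$ under the first congruence subgroup of $K_p$. The standard properties are as follows.
\begin{enumerate}
\item[(M1)] The functor $M$ is exact, with values in finite $R_\infty$-modules. If $M(\sigma)\ne0$ for a weight $\sigma$, then $\sigma\in W(\rbar)$.
\item[(M2)] The support of $M_1$ is a union of irreducible components of the spectra of the rings $R_\infty\widehat\otimes(\widehat\otimes_vR^{\st,\tau_v})$, with $\tau_v$ tame. It contains the component given by a potentially crystalline tuple $(C_v)$ if and only if $(C_v)$ is automorphic.
\item[(M3)] The Bernstein centre of $G_p$ acts on $M_1[1/p]$ as prescribed by $WD$ and the local Langlands correspondence.
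\end{enumerate}
Property (M2) is the usual consequence of $M_1$ being maximal Cohen--Macaulay. Property (M3) holds at each finite level by local-global compatibility, and passes to the limit.

If $x:R_\infty\to\Omega$ is a homomorphism to any field, put
$$\Pi_x=\varinjlim_H\Hom_{R_\infty}((M_\infty)_H,\Omega).$$
This is a smooth admissible representation of $G_p$ over $\Omega$, and
$$\Hom_H(W,\Pi_x)=\Hom_{R_\infty}(M(W),\Omega).$$

Suppose that $H$ is a product of standard parahoric subgroups, and that $W$ factors through its reductive quotient. Whenever ${\rm diag}(\pi_v1_j,1_{n-j})$ is central in the corresponding Levi subgroup, it defines a Hecke operator $U_{v,j}$ on $M(W)$. These operators commute and are functorial in $W$. We regard $M(W)$ as a module over the polynomial ring $R_\infty[U]$ which they generate. In characteristic zero, their eigenvalues are computed on the Jacquet module. So by (M3) the eigenvalues of $U_{v,j}$ are roots of $P_j$.

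For a generic flag $z$, let $I(z)$ be the representation of $\GL_n(K)$ over $\kappa$ induced from the character $\otimes_j(\chi_j\unr(a_j))\circ{\rm Art}_K$ of the lower triangular Borel subgroup $B^-$. It is irreducible, since the $a_j$ are distinct \cite{AHHV}.

\begin{prop}\label{ps}
Let $z_v$ be generic flags such that $(C(z_v))$ is automorphic. Then there is a homomorphism $x:R_\infty\to\kappa$, extending those underlying the $z_v$, such that $\Pi_x$ contains $\otimes_vI(z_v)$.
\end{prop}

\begin{proof}
Lift $z_v$ to a $\Lambda_v$-point of $\B^{\chi_v}_{\rhobar_v}$, with parameters $\alpha_{v,j}$. Let $A_v\subset\Lambda_v$ be generated by the image of $R_{\rhobar_v}$ and the products $\alpha_{v,1}\cdots\alpha_{v,j}$. These products are roots of the $P_j$, so $A_v$ is finite over $R_{\rhobar_v}$.

A completed tensor product over $\F$ is flat over each factor. So, after enlarging $\kappa$, the maps $A_v\to\kappa$ extend to $\widehat\otimes_vA_v$. The extension factors through the quotient $A$ of this ring by some minimal prime, and by flatness $A$ contains each $A_v$. Sending the remaining variables of $R_\infty$ to zero, we obtain maps $y:R_\infty\to A$ and $x:R_\infty\to\kappa$.

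View $y$ as a point with values in an algebraic closure of ${\rm Frac}\,A$. By (M2) it lies in the support of $M_1$. Its Weil--Deligne representation at $v$ is $\oplus_j\tilde\chi_{v,j}\unr(q_v^{j-1}\alpha_{v,j})$, and no two of these characters have ratio $\unr(q_v)$. By (M3), $\Pi_y$ contains the corresponding irreducible principal series. It therefore contains a nonzero vector on which the Iwahori subgroup acts by $\tilde\chi$ and $U_{v,j}$ acts by $\alpha_{v,1}\cdots\alpha_{v,j}$.

Thus the resulting $A$-point of $\Spec R_\infty[U]$ lies in the support of $M(\tilde\chi)$, and so does its specialization to $\kappa$. This gives a nonzero vector in $\Pi_x$ on which the Iwahori subgroup acts by $\chi$ and $U_{v,j}$ acts by $a_{v,1}\cdots a_{v,j}\neq0$. The vector lies in the ordinary part of $\Pi_x$. The functor of ordinary parts is right adjoint to induction from $B^-$ \cite{Emerton,Vigneras}, so we obtain a nonzero map $\otimes_vI(z_v)\to\Pi_x$. It is injective by irreducibility.
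\end{proof}

\begin{prop}\label{move}
If $(C(z_v))$ is automorphic, then it remains so when one flag $z_{v_0}$ is replaced by a flag $z'_{v_0}$ obtained from it by a step.
\end{prop}

\begin{proof}
A step of type (a) does not change the component, so consider a step of type (b), with index $i$. Choose an allowed extension $F'$ over which the characters of $z_{v_0}$ and $z'_{v_0}$ become trivial. Write $z_w$ and $z'_w$ for the restricted flags at the places $w$ of $F'$. By Lemma \ref{descent} we may apply Proposition \ref{ps} over $F'$, and we obtain a point $x$.

For each $w\mid v_0$ there is a cuspidal representation $\Theta_w$ of $\GL_2(k_w)$ whose reduction has a trivial constituent. Indeed, the character of the projective cover of the trivial representation vanishes at a nontrivial unipotent element. Only cuspidal characters are negative there, and the trivial character occurs in this projective cover. So a cuspidal character occurs too, and Brauer reciprocity applies.

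Let $H_w$ be the parahoric subgroup with a single $2\times2$ block in positions $i,i+1$ if $w\mid v_0$, and the Iwahori subgroup otherwise. Let $W$ be a lattice in the representation of $H=\prod H_w$ given by $\Theta_w$ on these blocks and by $\tilde\chi_w$ for $w\nmid v_0$. Its reduction has a one-dimensional constituent $W_0$ which is trivial at each $w\mid v_0$.

The representation $\otimes_wI(z_w)$ contains a nonzero function which is supported on $B^-H$ and transforms by $W_0$. On this function each of the operators $U_{w,j}$ acts by $a_{w,1}\cdots a_{w,j}$. So $x$ and these eigenvalues define a point of the support of $M(W_0)$, and hence of the support of $M(W)$. The module $M(W)$ is $\OO$-flat by (M1). The point therefore lifts to a point $y:R_\infty[U]\to\Lambda$ of its support.

By (M2) and (M3), each $y_w$ satisfies the hypotheses of Lemma \ref{lift}, in situation (II) if $w\mid v_0$ and in situation (I) otherwise. By that lemma and the observation following it, $y_w$ lies on a unique component, and this component is potentially crystalline. By (M2) these components form an automorphic tuple. If $w\nmid v_0$, the component is $C(z_w)$. If $w\mid v_0$, Lemma \ref{ranktwo} shows that after a further allowed extension it restricts into the same component as $C(z'_w)$. Lemma \ref{descent} now gives the result.
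\end{proof}

\begin{proof}[Proof of Theorem \ref{accmod}]
Choose an allowed extension over whose completions all the $z_v$ are obtained from basic flags by finitely many steps. The components of basic flags form an automorphic tuple. Applying Proposition \ref{move} repeatedly and then Lemma \ref{descent}, we find that $(C(z_v))$ is automorphic over $F$. Let $x$ be given by Proposition \ref{ps}. By Frobenius reciprocity $\sigma_v$ embeds in $I(z_v)$. So $\otimes_v\sigma_v$ embeds in $\Pi_x$, and $M(\otimes_v\sigma_v)\ne0$. We conclude by (M1).
\end{proof}

\section{Kisin modules with descent data}

\subsection{Review}

Let $K_N/K$ be unramified of degree $N$. From now on
$$L=K_N(\pi^{1/(q^N-1)}),$$
with $N$ sufficiently divisible. Let $u$ be the variable of Kisin modules over $K$, and let $u_L=u^{1/(q^N-1)}$ be the variable over $L$.

Let $A$ be a reduced $\F$-algebra. A \emph{small module} over $A$ is a finite projective $(k_L\otimes A)[[u_L]]$-module $\M$ with a semilinear Frobenius $\varphi$ whose determinant, at each embedding of $k_L$, is a unit times $u^r$ for some rational $r\in[0,e]$. It is \emph{\'etale} if every $r$ is zero. \emph{Descent data} means a semilinear action of $\Gal(L/K)$ commuting with $\varphi$. We use covariant functors.

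\begin{lemma}\label{functor}
A small module $\M$ determines a $(\varphi,\Gamma)$-module $D(\M)$ for $L$, whose restriction to the Kummer tower $L_\infty$ corresponds to $\M[1/u]$. Descent data on $\M$ descends $D(\M)$ to $K$. This construction is functorial and exact, and commutes with change of $A$.
\end{lemma}

\begin{proof}
We treat the case with descent data; the other is the same. Stacks of Kisin modules are of finite type, so we may assume that $A$ is of finite type. Let $\T$ be the stack of $(\varphi,\Gamma)$-modules for $K$ in characteristic $p$ whose restriction to $L$ lies in the crystalline stack with Hodge--Tate weights in $[0,1]$. It is algebraic and of finite type in each rank, and it maps to the stack $\mathcal R$ of \'etale $\varphi$-modules for $K_\infty$ \cite[\S3.7]{EG}.

Restriction from $G_L$ to $G_{L_\infty}$ is fully faithful on finite flat representations \cite[Theorem 3.4.3]{Breuil}, and $G_K=G_LG_{K_\infty}$. Testing on finite rings, we conclude that
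$$\T\times_{\mathcal R}\Spec A\longrightarrow\Spec A$$
is a monomorphism of finite type.

It has a section over each finite quotient of $A$. Indeed, since $A$ is reduced, $\M$ lies in the special fibre of the flat local model for a Hodge type which is $(1,0,\dots,0)$ or $0$ at each embedding \cite{PR}. By \cite[\S2]{Kisin}, the representation of $G_{L_\infty}$ extends to a point of the crystalline stack for $L$. By full faithfulness, this extension and the action of $G_{K_\infty}$ glue to an action of $G_K$.

The monomorphism is thus \'etale and surjective, so it is an isomorphism. This defines $D(\M)$. A morphism $\M\to\M'$ can be encoded as a unipotent automorphism of $\M\oplus\M'$, which gives functoriality. Exactness can be checked over $W(\mathbb C_p^\flat)_A$, where $D(\M)$ and the $\varphi$-module become the same \cite[\S2.7]{EG}.
\end{proof}

Put $f_L=[k_L:\F_p]$. If $\M$ is \'etale, then $D(\M)$ is unramified over $L$, with Frobenius given by $\varphi^{f_L}$ on $\M/u_L\M$. In general, suppose that the part of $\M/u_L\M$ on which $\varphi$ is bijective is a direct summand. The usual limit $\lim_k\varphi^k(\text{a lift of }\varphi^{-k}x)$ lifts it to an \'etale submodule $\M^{\rm et}\subset\M$.

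Let $\KK_d$ be the reduced stack of small modules of rank $d$, without descent data, for which every $r$ equals $e$. It is smoothly equivalent to a product of Schubert varieties in the affine Grassmannian, and so it is normal \cite{PR}. Let $\KK_d^{\rm ord}$ be the open substack where $\varphi^{f_L}$ has $d-1$ nonzero eigenvalues on $\M/u_L\M$. Over it, $\M^{\rm et}$ is defined and has rank $d-1$.

\subsection{Splitting off a character}

We call a $(\varphi,\Gamma)$-module over $\kappa$ \emph{irreducible} if it is an unramified twist of an irreducible $\Fpbar$-representation. The next lemma is the only place where we use the hypothesis $e\ge p$.

\begin{lemma}\label{degen}
Suppose that $e\ge p$ and $d\ge2$. Let $\psi:G_K\to\F^\times$ be any character, and let $\varrho$ be a $(\varphi,\Gamma)$-module over $\kappa$ which is either
\begin{enumerate}
\item[(A)] irreducible of rank $d$, or
\item[(B)] the sum of an irreducible module of rank $d-1$ and a character.
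\end{enumerate}
Then there is $\M\in\KK_d(\kappa[[t]])$, with descent data, having the following properties.
\begin{enumerate}
\item $D(\M/t)=\varrho$. Without its descent data, $\M/t$ is a direct sum of modules of rank one, none of them \'etale. In case {\rm (B)} this refines the given decomposition.
\item The generic fibre of $\M$ lies in $\KK_d^{\rm ord}$. There $D(\M/\M^{\rm et})$ is an unramified twist of $\psi$, and $D(\M^{\rm et})$ is induced from a character of $G_{K_{d-1}}$ whose value at Frobenius is transcendental over $\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
We define modules over $k$ and extend scalars to $k_L$. The embeddings of $k$ are indexed by $\Z/f$, in such a way that $\varphi$ raises the index by one. We record inertial descent data by giving each basis vector $b$ a \emph{label} $\ell\in\Z_{(p)}/\Z$, meaning that $u^{-\ell}b$ is invariant.

Consider a cycle of basis vectors $b_i$, $i\in\Z/fh$, with labels $\ell_i$ and
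$$\varphi(b_i)=\lambda_iu^{r_i}b_{i+1},\qquad r_i\equiv p\ell_i-\ell_{i+1}\pmod\Z .$$
The corresponding representation is induced from a character of $G_{K_h}$. Its value at Frobenius is $\prod_i\lambda_i$ times a root of unity. Computing $\varphi^{fh}(u^{-\ell_0}b_0)$ shows that its restriction to inertia is classified by
\begin{equation}\label{theta}
\theta=\frac1{q^h-1}\sum_{i=0}^{fh-1}p^{fh-1-i}r_i-\ell_0\ \in\ \tfrac1{q^h-1}\Z/\Z .
\end{equation}
Conjugating the character multiplies $\theta$ by a power of $q$.

We build $\M$ from vectors $g_i$ ($i\in\Z/f(d-1)$) with labels $p^i\beta$, and vectors $h_s$ ($s\in\Z/f$) with labels $p^sc$. Here $(q^{d-1}-1)\beta=0$ and $(q-1)c=0$ in $\Z_{(p)}/\Z$. Choose $c$ so that $e/(p-1)-c$ is the invariant $\theta$ of $\psi$; we will choose $\beta$ below. Set $\varphi(g_i)=g_{i+1}$ for $f\le i<f(d-1)$, and
$$(\varphi(g_s),\varphi(h_s))=(g_{s+1},h_{s+1})A_s\qquad(0\le s<f),$$
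where each $A_s$ has one of the two forms
$$T(x)=\begin{pmatrix}u^x+t^2&tu^{b}\\ tu^{e-x-b}&u^{e-x}\end{pmatrix},\qquad S(\xi)=\begin{pmatrix}t&u^{e-\xi}\\ u^\xi&0\end{pmatrix}.$$
Here $x\in\{0,\dots,p-1\}$, while $b\in[0,1)$ and $\xi\in(0,p]$ satisfy
$$b\equiv p^{s+1}(c-\beta),\qquad\xi\equiv p^{s+1}(\beta-c)\pmod\Z .$$
These congruences make $\varphi$ commute with the descent data.

Since $e\ge p$, both matrices are integral, and their second rows vanish modulo $u_L$. Their determinants are $\pm u^e$. So, on the generic fibre, $\varphi$ maps $\M/u_L\M$ into the span of the $g_i$, and permutes the lines spanned by the $g_i$ cyclically. Hence the generic fibre lies in $\KK_d^{\rm ord}$, and $\M^{\rm et}$ is a cycle for which $\prod\lambda_i$ is a nonconstant polynomial in $t$. The quotient has label $c$ and all exponents equal to $e$. This proves (2).

It remains to choose $\beta$ and the $A_s$ so that $D(\M/t)$ and $\varrho$ agree on inertia. We can then match the Frobenius values by multiplying $\varphi(g_0)$ and $\varphi(h_0)$ by elements of $\kappa^\times$. Put $e^*=e(q-1)/(p-1)$.

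\smallskip
\emph{Case} (B). Take $A_s=T(x_s)$ for all $s$, and put $X=\sum_sp^{f-1-s}x_s$. Modulo $t$, the $h_s$ and the $g_i$ form two cycles, whose invariants \eqref{theta} are
$$\frac{e^*-X}{q-1}-c\qquad\text{and}\qquad\frac{q^{d-2}X}{q^{d-1}-1}-\beta .$$
Choose $X\in\{1,\dots,q-1\}$ to obtain the required first value, and then $\beta$ to obtain the second. Both cycles have a positive exponent, since $X>0$ and $x_s<e$.

\smallskip
\emph{Case} (A). Take $A_s=T(x_s)$ for $s<f-1$ and $A_{f-1}=S(\xi)$, and put
$$X=\xi+\sum_{s<f-1}p^{f-1-s}x_s .$$
Every $X\in(0,q]$ can be written in this form. Modulo $t$ there is a single cycle. Starting at $h_0$, it passes through the $h_s$, then the $g_i$ with $i\ge f$, and then $g_0,\dots,g_{f-1}$. Its invariant is $y-c$, where
$$(q^d-1)y=q^{d-1}(e^*-X)+X .$$
As $X$ runs over $(0,q]$, the class of $y$ runs over the complement in $\mathbb R/\Z$ of a half-open arc of length
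$$\delta=\frac{q-1}{q^d-1}\le\frac1{q+1}.$$

Let $\theta$ be an invariant of $\varrho$. We claim that one of the classes $q^k\theta+c$ lies outside this arc. Since $\varrho$ is irreducible, $w=(q-1)\theta$ is nonzero in $\mathbb R/\Z$. If the claim fails, then every $q^kw$ has distance less than $\delta$ from $0$. As $q\delta\le1-\delta$, the distance of $q^{k+1}w$ from $0$ is then exactly $q$ times that of $q^kw$ for every $k$. This is absurd.

After conjugating $\theta$ we can therefore find $X\in(0,q]$ with $y-c\equiv\theta$. Since $(q^d-1)y\in\Z$, we have $(q^{d-1}-1)X\in\Z$. So the solution $\beta$ of $q(\beta-c)\equiv\xi$ is killed by $q^{d-1}-1$, as required.

\smallskip
In both cases, each cycle splits over $k_L$ into modules of rank one, each of which runs through the whole cycle. None of them is \'etale. This proves (1).
\end{proof}

\section{Rank $n$ calculations}

We now prove Theorem \ref{exist}, by descending induction on an integer $m\le n$.

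\subsection{Stages}

Let $\T$ be a reduced stack of finite type over $\F$, carrying a $(\varphi,\Gamma)$-module $D_m$ of rank $m$ for $K$ or for $L$. Let $\QQ(\T)$ be the stack of successive extensions, near $\rhobar$, whose graded pieces are $D_m$ followed by the characters $\omega^{1-j}\chi_j\unr(a_j)$ for $m<j\le n$. By Lemma \ref{smooth} it is regular over $\T\times\Gm^{n-m}$. This has two consequences.
\begin{enumerate}
\item[(Q1)] If $\T$ is normal, then so is $\QQ(\T)$. Each point then lies on exactly one irreducible component, and that component dominates a component of $\T\times\Gm^{n-m}$.
\item[(Q2)] Given a $\kappa$-point $z$ of $\QQ(\T)$, any deformation over $\kappa[[t]]$ of its image in $\T$ lifts, with the same $a_j$, to a deformation of $z$ over a local domain which dominates $\kappa[[t]]$.
\end{enumerate}
To see (Q2), pull back to $\kappa[[t]]$, localize a chart at $z$, and divide by a minimal prime.

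Let $\m=(m_1,\dots,m_r)$ be an ordered partition of $m$. Let $\U_\m=\prod_i[\GL_{m_i}/\GL_{m_i}]$ be the stack of ordered direct sums of unramified representations of $G_L$ of ranks $m_i$. Let $\Ut_\m$ classify in addition a stable full flag in each summand. Both stacks are smooth. The morphism $\Ut_\m\to\U_\m$ is proper, and it is \'etale where the Frobenius eigenvalues are distinct. Its fibre is connected at any point where Frobenius is scalar on each summand.

The $(\varphi,\Gamma)$-module on $\QQ(\Ut_\m)$ has a full filtration. The generic point of each component is a generic flag, by (Q1). Any two generic flags on the same component are related by a step of type (a). So if one of them is accessible then all are, and in that case we call the component \emph{accessible}.

\begin{defn}
A \emph{stage of level $m$} is a $\kappa$-point $z$ near $\rhobar$, defined over $K$, with a filtration $D_m\subset\cdots\subset D_n$ as above and a decomposition $D_m=\varrho_1\oplus\cdots\oplus\varrho_r$ into irreducible modules. We require that the elements $\det\varrho_i(\Phi)$ and $a_{m+1},\dots,a_n$ be multiplicatively independent.
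\end{defn}

Let $\m$ be the sequence of ranks of the $\varrho_i$. Each $\varrho_i$ is unramified and scalar over $L$, so $z_L$ is a point of $\QQ(\U_\m)$, and its fibre in $\QQ(\Ut_\m)$ lies on a single component $\Gamma(z)$. We call $z$ \emph{good} if $\Gamma(z)$ is accessible. This does not depend on $L$, since restriction carries generic flags on $\Gamma(z)$ to generic flags on the corresponding component over a larger field.

Write $\rhobar=\oplus_i\rhobar_i$ with the $\rhobar_i$ irreducible. The deformation $\oplus_i\rhobar_i\otimes\unr(1+t_i)$ gives a stage of level $n$. It is good, because over $L$ it is a specialization of a basic flag.

A good stage of level $1$ is an accessible generic flag. Its first character is $\chi_1$, since the determinant is constant on inertia near $\rhobar$. Theorem \ref{exist} therefore follows from the next proposition.

\subsection{The inductive step}

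\begin{prop}
Suppose that $e\ge p$. If there is a good stage of level $m\ge2$, then there is a good stage of level $m-1$.
\end{prop}

\begin{proof}
Let $z$ be a good stage of level $m$. Put $\varrho=\varrho_r$ if $m_r\ge2$, and $\varrho=\varrho_{r-1}\oplus\varrho_r$ otherwise. Let $d$ be the rank of $\varrho$, let $\m_0$ be the sequence of ranks of the other summands, and put $\m'=(\m_0,d-1)$. Apply Lemma \ref{degen} to $\varrho$ with $\psi=\omega^{1-m}\chi_m$, and let $\M$ be the resulting module.

By (Q2) over $K$, the point $z$ has a generization $z'$ at which $\varrho$ is replaced by the generic fibre of $D(\M)$. At $z'$, let $D_{m-1}$ be the sum of the other summands and $\varrho'=D(\M^{\rm et})$. The value $\det\varrho'(\Phi)$ is transcendental over $\kappa$, and $\det\varrho$ is unchanged. So the values at $\Phi$ of the determinants of all the pieces remain multiplicatively independent. Thus $z'_L$ is a point of $\QQ(\U_{\m'})$, at which Frobenius is scalar on each summand.

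\smallskip
\emph{Part 1: a chain of accessible flags over $L$.} The stack $\T=\U_{\m_0}\times\KK_d$ is normal. Equipped with $\M/t$, the point $z_L$ lies on a unique component $\Delta$ of $\QQ(\T)$. Its generization $z'_L$ lies on $\Delta$ too.

Decompose the summands other than $\varrho$ into lines, and write $\M/t=\M_1\oplus\cdots\oplus\M_d$ as in Lemma \ref{degen}. Twisting these $m$ lines independently by unramified characters gives a family over $\Gm^m$. By (Q1), $z_L$ has a generization $z_1$ in $\QQ(\Gm^m)$ which is a generic flag. It lies on $\Gamma(z)$, so it is accessible. It also lies on $\Delta$.

We construct accessible generic flags $z_1,\dots,z_d$ on $\Delta$ with the following property. The small module at $z_j$ is $\M'\oplus\M_{j+1}\oplus\cdots\oplus\M_d$ (with the $\M_i$ twisted as at $z_1$). Here $\M'$ is upper triangular of rank $j$, its first $j-1$ graded pieces are \'etale, and its last is not. The flag $z_j$ induces the corresponding filtration.

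Suppose that $z_j$ is given, with $j<d$, and enlarge $\kappa$ so that $z_j$ is a $\kappa$-point. At the $s$th embedding of $k_L$, we may assume that the block of $\varphi$ in positions $j,j+1$ is ${\rm diag}(\lambda_su^{r_s},\lambda'_su^{r'_s})$ with $\lambda_s,\lambda'_s\in\kappa^\times$. Using a new variable $t$, replace this block by
$$\begin{pmatrix}u^{r_s}+t^2&t\\ tu^{r'_s}&u^{r'_s}\end{pmatrix}\begin{pmatrix}\lambda_s&0\\0&\lambda'_s\end{pmatrix},$$
and leave all other entries alone. The determinant is unchanged, so this is a deformation in $\KK_d$. It retains every term of the filtration except the $j$th.

Let $\alpha\in\kappa[t]$ be the trace of $\varphi^{f_L}$ on the new block modulo $u_L$. It has degree exactly $2f_L$, since only the product of the upper left entries contributes in that degree. It vanishes at $t=0$, since neither of the two graded pieces of the old block is \'etale. The determinant of $\varphi^{f_L}$ on the block is zero modulo $u_L$. So the generic fibre of the block has an \'etale line, with Frobenius $\alpha$, and a quotient which is not \'etale.

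By Lemma \ref{functor} and (Q2), we obtain a generization $z_{j+1}$ with a full filtration of the required shape. It is a generic flag, because $\alpha$ is transcendental over $\kappa$ and the determinant of the block is unchanged. Since $\alpha\in t\kappa[[t]]$, it is obtained from $z_j$ by a step of type (b). So it is accessible.

\smallskip
\emph{Part 2: comparison with $z'$.} Consider the open part of $\Delta$ which lies over $\KK_d^{\rm ord}$ and on which the additional groups $H^2$ required at level $m-1$ vanish. It is irreducible and contains both $z_d$ and $z'_L$. Passing to $\M^{\rm et}$ maps it to $\QQ(\U_{\m'})$. Hence $z_d$ and $z'_L$ lie on the same component $\Gamma_0$ of $\QQ(\U_{\m'})$.

Let $\Gamma$ be the component of $\QQ(\Ut_{\m'})$ through $z_d$. It is accessible by Part 1. The morphism $\Gamma\to\Gamma_0$ is proper, and \'etale at $z_d$, so it is surjective. Thus $\Gamma$ meets the fibre over $z'_L$. That fibre is connected, so $\Gamma$ contains it. By properness, $\Gamma$ then contains every point lying over a generization of $z'_L$.

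\smallskip
\emph{Part 3: decomposing $\varrho'$.} The induced representation $\varrho'$ may be reducible. In any case it has the form $\Ind_{K_h}^K(\vartheta\otimes V)$, where $\vartheta$ is an $\Fpbar$-valued character with irreducible induction and $V$ is unramified. Let the Frobenius matrix of $V$ vary in the general linear group, and let the other summands vary by unramified twists. By (Q1), $z'$ has a generization $z''$ at which $\varrho'$ becomes a sum of irreducible modules and all the Frobenius values are independent.

This point $z''$ is a stage of level $m-1$, whose partition $\m''$ refines $\m'$. Its restriction $z''_L$ is a generization of $z'_L$ in $\QQ(\U_{\m'})$. By Part 2, the natural morphism $\QQ(\Ut_{\m''})\to\QQ(\Ut_{\m'})$ therefore carries $\Gamma(z'')$ into $\Gamma$. Hence $z''$ is good.
\end{proof}

This proves Theorem \ref{exist}, and with it Theorems \ref{main} and \ref{local}.

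\begin{thebibliography}{CEGGPS}

\bibitem[AHHV]{AHHV} N. Abe, G. Henniart, F. Herzig and M.-F. Vign\'eras, \emph{A classification of irreducible admissible mod $p$ representations of $p$-adic reductive groups}, J. Amer. Math. Soc. 30 (2017).

\bibitem[BGG1]{BLGG} T. Barnet-Lamb, T. Gee and D. Geraghty, \emph{Serre weights for rank two unitary groups}, Math. Ann. 356 (2013).

\bibitem[BGG2]{BLGGn} T. Barnet-Lamb, T. Gee and D. Geraghty, \emph{Serre weights for $U(n)$}, J. Reine Angew. Math. 735 (2018).

\bibitem[BGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem[BLL]{BLL} R. Bartlett, B. V. Le Hung and B. Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, arXiv:2604.17466.

\bibitem[BGK]{BGK} B. Bhatt, T. Gee and M. Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.

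\bibitem[Bre]{Breuil} C. Breuil, \emph{Integral $p$-adic Hodge theory}, Adv. Stud. Pure Math. 36 (2002).

\bibitem[BHS]{BHS} C. Breuil, E. Hellmann and B. Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).

\bibitem[CEGGPS]{CEGGPS} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v{s}k\=unas and S. W. Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. 4 (2016).

\bibitem[CHT]{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem[CDT]{CDT} B. Conrad, F. Diamond and R. Taylor, \emph{Modularity of certain potentially Barsotti--Tate Galois representations}, J. Amer. Math. Soc. 12 (1999).

\bibitem[Eme]{Emerton} M. Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups I}, Ast\'erisque 331 (2010).

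\bibitem[EG]{EG} M. Emerton and T. Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Studies 215 (2023).

\bibitem[Gee]{Gee} T. Gee, \emph{A modularity lifting theorem for weight two Hilbert modular forms}, Math. Res. Lett. 13 (2006).

\bibitem[GG]{GG} T. Gee and D. Geraghty, \emph{Companion forms for unitary and symplectic groups}, Duke Math. J. 161 (2012).

\bibitem[GHS]{GHS} T. Gee, F. Herzig and D. Savitt, \emph{General Serre weight conjectures}, J. Eur. Math. Soc. 20 (2018).

\bibitem[GLS]{GLS} T. Gee, T. Liu and D. Savitt, \emph{The weight part of Serre's conjecture for $\GL(2)$}, Forum Math. Pi 3 (2015).

\bibitem[GS]{GS} T. Gee and D. Savitt, \emph{Serre weights for mod $p$ Hilbert modular forms: the totally ramified case}, J. Reine Angew. Math. 660 (2011).

\bibitem[Ima]{Imai} N. Imai, \emph{On the connected components of moduli spaces of finite flat models}, Amer. J. Math. 132 (2010).

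\bibitem[Ki1]{KisinPST} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem[Ki2]{Kisin} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem[LLLM1]{LLHLM} D. Le, B. V. Le Hung, B. Levin and S. Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).

\bibitem[LLLM2]{extremal} D. Le, B. V. Le Hung, B. Levin and S. Morra, \emph{Extremal weights and a tameness criterion for mod $p$ Galois representations}, J. Eur. Math. Soc. 28 (2026).

\bibitem[Lee]{Lee} H. Lee, \emph{Spectral mod $p$ Satake isomorphism for $\GL_n$}, arXiv:2402.14011.

\bibitem[PR]{PR} G. Pappas and M. Rapoport, \emph{Local models in the ramified case I. The EL-case}, J. Algebraic Geom. 12 (2003).

\bibitem[Sav]{Savitt} D. Savitt, \emph{Modularity of some potentially Barsotti--Tate Galois representations}, Compos. Math. 140 (2004).

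\bibitem[Sho]{Shotton} J. Shotton, \emph{The Breuil--M\'ezard conjecture when $l\neq p$}, Duke Math. J. 167 (2018).

\bibitem[SW]{SW} C. Skinner and A. Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).

\bibitem[Vig]{Vigneras} M.-F. Vign\'eras, \emph{The right adjoint of the parabolic induction}, Progr. Math. 319 (2016).

\bibitem[Wan]{Wang} S. Wang, \emph{On the Emerton--Gee stack of potentially semistable representations}, arXiv:2608.07936.

\end{thebibliography}

\end{document}
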